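\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Ot}{\mathcal{O}_2}
\newcommand{\Oa}{$\mathcal{O}$-algebra}
\newcommand{\CF}[1]{C^*(\mathbb{F}_{#1})}
\newcommand{\Pri}{\operatorname{Prim}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Cyl}{\operatorname{Cyl}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\wt}{\widetilde}

\begin{document}
\title{The primitive ideal space of a free group does not depend on the rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the full $C^*$-algebras of the free groups $\mathbb{F}_n$, $2\leq n\leq\infty$, become isomorphic when tensored with the Cuntz algebra $\Ot$. Hence their primitive ideal spaces are homeomorphic. This follows from a characterization of the non-exact algebra $\CF{2}\otimes\Ot$ that parallels Toru\'nczyk's characterization of the Hilbert cube. We also obtain a homeomorphism extension theorem. It shows that the topology of the primitive ideal space cannot tell a finite dimensional irreducible representation from the trivial one.
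\end{abstract}
\maketitle

\section{Introduction}\label{S:intro}

The primitive ideal space of the full $C^*$-algebra $\CF{n}$ of a non-abelian free group is very far from being Hausdorff. It has a dense point, see \cite{Ch}. Thus all its closed subsets are limit sets and its complete regularization, the quotient studied by Archbold and Somerset \cite{AS} and by Lazar \cite{L}, is a single point. Still, one might expect this space to remember $n$. The algebras are distinguished by their $K_1$-groups, and the characters of $\mathbb{F}_n$ form a closed copy of the $n$-torus in $\Pri(\CF{n})$.

We shall prove in Theorem \ref{T:free} that
\[
 \CF{m}\otimes\Ot\cong\CF{n}\otimes\Ot,\qquad 2\leq m,n\leq\infty ,
\]
so all the spaces $\Pri(\CF{n})$ are homeomorphic. Moreover, two properties single out this algebra among the separable unital $\Ot$-stable ones: its homomorphisms into such algebras lift from quotients, up to approximate unitary equivalence, and they can be approximated by surjections. The model is the theorem of Toru\'nczyk \cite{To}, by which the Hilbert cube is the only compact absolute retract such that maps of compacta into it can be approximated by embeddings. Theorem \ref{T:extension} is a counterpart of Anderson's homeomorphism extension theorem \cite{An}. It implies, for instance, that every homeomorphism of the torus of characters extends to $\Pri(\CF{n})$.

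For nuclear algebras, Kirchberg showed that the primitive ideal space is a complete invariant of separable unital $\Ot$-stable algebras, see \cite{G}. Our algebras are not even exact, and we go in the opposite direction, obtaining the homeomorphism from the isomorphism. Independence of the rank was established recently for the free group factors \cite{OA}, for the $C^*$-algebras of semicircular systems \cite{Sh}, and for $C^*_r(\mathbb{F}_n)\otimes\Ot$ \cite[Corollary 5.3]{N}. These algebras are all simple, and we use neither these results nor their methods. The analogy between projective $C^*$-algebras and absolute retracts is developed in \cite{B}.

As in \cite{L}, a Hausdorff substitute for the space is needed. Here it consists of the approximate unitary equivalence classes of homomorphisms. We see in Section \ref{S:dom} that they behave like the points of a hyperspace, with direct sums in the role of unions. In Section \ref{S:AR} we learn to change a homomorphism near a quotient while keeping it monotone along a given deformation. Section \ref{S:iso} contains the main step: a controlled homotopy equivalence has an approximate inverse with arbitrarily fine control. Improving control by general position is a familiar idea in geometric topology, see for instance \cite{BFM}. Free groups are treated in Section \ref{S:free}.

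In the following, $C^*$-algebras and homomorphisms are unital. An \emph{\Oa} is a separable $C^*$-algebra $E$ with $E\cong E\otimes\Ot$; the zero algebra is admitted as a quotient. Approximate unitary equivalence is denoted by $\sim$. Sets of homomorphisms carry the point-norm topology. We put $E_\infty:=\ell^\infty(E)/c_0(E)\supset E$. A \emph{modulus} is a non-decreasing function $\omega:[0,\infty)\to[0,\infty)$ with $\lim_{\delta\to0}\omega(\delta)=0$.

We shall use the following facts from \cite{TW}. A separable algebra $E$ is an \Oa{} if and only if it contains approximately central copies of $\Ot$. In that case we fix an isomorphism $\kappa:E\otimes\Ot\to E$ whose inverse is equivalent to $x\mapsto x\otimes1$. Any two homomorphisms of $\Ot$ into an \Oa{} are equivalent. $\Ot$-stability passes to quotients and extensions. If the $E_n$ are \Oa s, the first fact shows that every separable subset of $\prod E_n$ lies in a subalgebra that is an \Oa, and that every separable subset of $\prod E_n/\bigoplus E_n$ commutes with a copy of $\Ot$. Finally, an \Oa{} has trivial $K_1$ and is $K_1$-injective \cite{J}, so its unitary group is connected.

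\section{Domination of homomorphisms}\label{S:dom}

A map $T:E\to E$ will be called \emph{inner} if $T(x)=\sum_{i=1}^kc_i^*xc_i$ with $c_i\in E$ and $\sum c_i^*c_i=1$. Inner maps can be composed and can be pushed forward by homomorphisms. They also lift from quotients: lift the column $(c_i)$ to a contraction and append one more entry.

In each separable algebra $A$ we fix a compact subset $S_A$ of the unit ball with dense linear span. For unital completely positive maps $\varphi,\psi:A\to E$ we put $|\varphi-\psi|:=\sup_{a\in S_A}\|\varphi(a)-\psi(a)\|$ and
\[
 e(\varphi,\psi):=\inf\{|\varphi-T\psi| \mid T\text{ inner}\},\qquad
 d(\varphi,\psi):=\max\{e(\varphi,\psi),e(\psi,\varphi)\}.
\]
We write $\varphi\preceq\psi$ when $e(\varphi,\psi)=0$. This is the usual approximate domination, see \cite{G}. It means that $\varphi$ is a pointwise limit of maps $T\psi$, so it does not depend on $S_A$.

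\begin{lem}\label{L:basic}
The function $e$ satisfies the triangle inequality and has the following properties.
\begin{itemize}
\item[(i)] $e(\theta\varphi,\theta\psi)\leq e(\varphi,\psi)$ for every homomorphism $\theta$. For every compact set of homomorphisms $\theta:B\to A$ there is a modulus $\omega$, independent of $E$, with $e(\varphi\theta,\psi\theta)\leq\omega(e(\varphi,\psi))$.
\item[(ii)] If $E$ is a $C(X)$-algebra, $X$ compact, then $e(\varphi,\psi)=\sup_xe(\varphi_x,\psi_x)$, where $\varphi_x,\psi_x$ are the maps into the fibres.
\item[(iii)] For maps $\varphi_n,\psi_n$ of $A$ into \Oa s $E_n$, the number $e((\varphi_n),(\psi_n))$ equals $\sup e(\varphi_n,\psi_n)$ in $\prod E_n$ and $\limsup e(\varphi_n,\psi_n)$ in $\prod E_n/\bigoplus E_n$.
\end{itemize}
\end{lem}

\begin{proof}
The triangle inequality and the first part of (i) are clear. The second part holds because contractions that are close on $S_A$ are close on any given compact set. For (ii), lift an almost optimal inner map from each fibre. By upper semicontinuity of the norm it serves also in the neighbouring fibres, and finitely many such maps can be combined by a partition of unity. In an \Oa{} the infimum defining $e$ can be taken over compressions by a single isometry: replace $(c_i)$ by $\sum s_ic_i$, where the $s_i$ are approximately central isometries with orthogonal ranges. This and the lifting of inner maps give (iii).
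\end{proof}

The next lemma is essentially known. Its first part is proved by the matrix trick of Connes, as in \cite{G}.

\begin{lem}\label{L:unique}
Let $A$ be separable and let $\varphi,\psi$ be homomorphisms of $A$ into an \Oa{} $E$.
\begin{itemize}
\item[(i)] There is a modulus $\omega$, depending only on $A$, such that $\inf_u|\varphi-\Ad u\circ\psi|\leq\omega(d(\varphi,\psi))$, where $u$ runs over the unitaries of $E$. Thus $\varphi\sim\psi$ if and only if $d(\varphi,\psi)=0$.
\item[(ii)] If $\varphi\sim\psi$, then $\varphi$ and $\psi$ are joined by a path of homomorphisms equivalent to $\varphi$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Suppose that $\varphi_n,\psi_n:A\to E_n$ satisfy $d(\varphi_n,\psi_n)\to0$. It suffices to show that the induced maps $\varphi,\psi$ into $Q:=\prod E_n/\bigoplus E_n$ are unitarily equivalent. There is an isometry $v\in Q$ with $\varphi=v^*\psi(\cdot)v$. Since $\varphi$ is multiplicative, $\psi(\cdot)v=v\varphi(\cdot)$. The same holds with the roles exchanged. Hence, in the commutant of $(\varphi\oplus\psi)(A)$ in $M_2(Q)$, each of the two diagonal projections is subequivalent to the other, and both are full. A copy of $\Ot$ commuting with $\varphi(A)$ and $\psi(A)$ shows that both are properly infinite with zero class in $K_0$. They are equivalent by \cite{Cu}, which gives the unitary.

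(ii) Let $\Ad u_n\circ\varphi\to\psi$. The unitary $v=(u_n^*u_{n+1})$ lies in $E_\infty\cap\varphi(A)'$ and commutes with a copy of $\Ot$ there. So it is a product of exponentials in this algebra. Lifting the exponents gives paths from $1$ to $u_n^*u_{n+1}$ that asymptotically commute with $\varphi(A)$, uniformly in the parameter. We obtain a unitary path $(u_t)_{t\geq0}$ with $u_0=1$ and $\Ad u_t\circ\varphi\to\psi$ as $t\to\infty$.
\end{proof}

Because of (ii), the end points of a path matter only up to equivalence. We shall concatenate paths with equivalent end points without comment. When two paths are being compared parameter by parameter, the connecting segments are inserted in both at the same place.

\begin{lem}\label{L:sup}
Let $(\varphi_x)$ be a continuous family of homomorphisms of $A$ into an \Oa{} $E$, indexed by a compact metrizable space $X$. There is a homomorphism $\bigvee_x\varphi_x:A\to E$, unique up to equivalence, such that
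\[
 e\Big(\bigvee_x\varphi_x,\psi\Big)=\sup_xe(\varphi_x,\psi)\quad\text{for all }\psi .
\]
Up to equivalence, $\bigvee$ commutes with composition by homomorphisms on either side. It can be chosen to depend continuously on further parameters.
\end{lem}

\begin{proof}
Embed $C(X)$ in $\Ot$. The family defines a homomorphism $\Phi:A\to E\otimes C(X)\subset E\otimes\Ot$, and we put $\bigvee\varphi_x:=\kappa\Phi$. Lemma \ref{L:basic}(ii) gives $e(\Phi,\psi\otimes1)\leq\sup_xe(\varphi_x,\psi)$. For $x\in X$, pure infiniteness gives isometries $v_n\in\Ot$ with $v_n^*fv_n\to f(x)1$ for all $f\in C(X)$. Hence $\varphi_x\otimes1\preceq\Phi$. This proves the formula, and the formula implies uniqueness. The other assertions follow from the construction, since $(\bigvee\varphi_x)\otimes1\sim\Phi$.
\end{proof}

In particular, each $\varphi_x$ is dominated by $\bigvee\varphi_x$, and $d(\bigvee\varphi_x,\bigvee\psi_x)\leq\sup_xd(\varphi_x,\psi_x)$.

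\section{Absolute retracts}\label{S:AR}

\begin{defn}
An \Oa{} $A$ is an \emph{absolute retract} if it has a homomorphism into $\Ot$ and if, for every surjection $q:E\to D$ of \Oa s and every homomorphism $\varphi:A\to D$, there is a homomorphism $\psi:A\to E$ with $q\psi\sim\varphi$. We call such a $\psi$ a \emph{lift} of $\varphi$.
\end{defn}

Suppose that $A=A_0\otimes\Ot$. For a homomorphism $\varphi_0$ of $A_0$ into an \Oa{} $E$ put $\varphi_0^\sharp:=\kappa(\varphi_0\otimes\id):A\to E$. This operation is continuous and it preserves equivalence and surjectivity. We have $\varphi_0^\sharp|_{A_0}\sim\varphi_0$. Also $(\varphi|_{A_0})^\sharp\sim\varphi$ for every $\varphi:A\to E$, since the two factor embeddings of $\Ot$ in $\Ot\otimes\Ot$ are equivalent. Now unitaries lift along surjections of \Oa s, the unitary groups being connected. It follows that \emph{$\CF{n}\otimes\Ot$ is an absolute retract for every $n\leq\infty$}.

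\begin{lem}\label{L:seq}
Let $A$ be an absolute retract and let $q_n:E_n\to D_n$ be surjections of \Oa s. Suppose that the homomorphisms $\Theta:A\to\prod E_n/\bigoplus E_n$ and $\varphi_n:A\to D_n$ induce the same map into $\prod D_n/\bigoplus D_n$. Then there are homomorphisms $\psi_n:A\to E_n$ with $q_n\psi_n\sim\varphi_n$ and $(\psi_n)\sim\Theta$.
\end{lem}

\begin{proof}
The data define a homomorphism into $\prod E_n/\bigoplus\ker q_n$. Its range lies in the image of an \Oa{} contained in $\prod E_n$. Take a lift into that algebra.
\end{proof}

\begin{lem}\label{L:paths}
For every absolute retract $A$ there is a modulus $\omega_A$ such that the following holds for all surjections $q:E\to D$ of \Oa s and all homomorphisms $\varphi_0,\varphi_1:A\to E$.
\begin{itemize}
\item[(i)] If $(\theta_s)$ is a path from $q\varphi_0$ to $q\varphi_1$, there is a path $(\varphi_t)$ from $\varphi_0$ to $\varphi_1$ such that each $q\varphi_t$ is equivalent to some $\theta_s$.
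\item[(ii)] If $q\varphi_0\sim q\varphi_1$ and $d(\varphi_0,\varphi_1)\leq\delta$, where $\delta>0$, there is a path $(\varphi_t)$ from $\varphi_0$ to $\varphi_1$ with $q\varphi_t\sim q\varphi_0$ and $d(\varphi_t,\varphi_0)\leq\omega_A(\delta)$.
\item[(iii)] Let $D=0$ and $\eta>0$. There is an $N$, depending only on $A$, $\delta$ and $\eta$, such that the path in \textup{(ii)} can be chosen with $d(\varphi_s,\varphi_t)\leq\eta$ for $|s-t|\leq1/N$.
\end{itemize}
\end{lem}

\begin{proof}
(i) The maps $\varphi_0,\varphi_1$ and the path $(\theta_s)$ form a homomorphism $\theta$ into the quotient $R$ of $C([0,1],E)$ by $C_0((0,1),\ker q)$. Take a lift of $\theta$.

(ii) Choose all the $\theta_s$ equivalent. By Lemma \ref{L:basic}(ii), $\theta$ is within $d$-distance $\delta$ of the image in $R$ of the constant path $\varphi_0$. Consider any sequence of such data with $\delta_n\to0$. By Lemma \ref{L:unique}(i) we can conjugate the corresponding maps $\theta^n$ so that their differences from the images of the constant paths tend to $0$ pointwise. Lemma \ref{L:seq} then gives lifts of $\theta^n$ whose $d$-distances from the constant paths tend to $0$. As the sequence was arbitrary and lifts always exist, a modulus $\omega_A$ exists.

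(iii) Otherwise choose for every $N$ a pair of maps into an algebra $E_N$ for which $N$ fails. The two product maps into $\prod E_N$ are at distance at most $\delta$. This remains true in a suitable \Oa{} inside the product. Join them there by (ii). The path is uniformly continuous, so its coordinates give a contradiction for large $N$.
\end{proof}

Let $q:E\to D$ be a surjection of \Oa s. The algebra
\[
 \Cyl(q):=\{(x,g)\in E\oplus C([0,1],D) \mid g(0)=q(x)\}
\]
is a quotient of $C([0,1],E)$. Its fibre is $E$ at $0$ and $D$ elsewhere, and it contains $E$ as the constants. A homomorphism $\varphi$ of an absolute retract into $\Cyl(q)$ will be called a \emph{collar}. It consists of a homomorphism $\varphi_*$ into $E$, its \emph{base}, and a path $(\varphi_t)$ of homomorphisms into $D$ that starts at $q\varphi_*$. The $d$-distance between two collars is computed fibrewise.

We now deform the base along the path by means of a quasicentral approximate unit. This device is standard in lifting problems, see \cite{LS}. The point of the lemma is its last assertion.

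\begin{lem}\label{L:collar}
Let $\Gamma$ be a finite set of endomorphisms $\gamma$ of $E$ that preserve $J:=\ker q$, and denote by $\bar\gamma$ the induced endomorphisms of $D$. There are a homomorphism $\Lambda:\Cyl(q)\to E_\infty$ which is the identity on $E$ and, for each collar $\varphi$, homomorphisms $\varphi^{(n)}$ into $E$ such that:
\begin{itemize}
\item[(i)] $q\varphi^{(n)}\sim\varphi_1$ for all $n$, and $(\varphi^{(n)})\sim\Lambda\varphi$.
\item[(ii)] If $\varphi$ and $\psi$ are collars defined on $B$ and $A$, and $\alpha:A\to B$ is a homomorphism, then $\limsup d(\varphi^{(n)}\alpha,\psi^{(n)})\leq d(\varphi\alpha,\psi)$. If $\psi$ is constant, $\psi^{(n)}$ can be replaced here by $\psi_*$.
\item[(iii)] Suppose that $\varphi_t\preceq\varphi_s$ whenever $t\geq s$. If $\gamma\in\Gamma$ satisfies $e(\gamma\varphi_*,\varphi_*)\leq\eta$ and $e(\bar\gamma\varphi_t,\varphi_t)\leq\eta$ for all $t$, then $\limsup e(\gamma\varphi^{(n)},\varphi^{(n)})\leq\eta$.
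\end{itemize}
\end{lem}

\begin{proof}
Let $(u_i)$ be an approximate unit of $J$, quasicentral in $E$, with $u_{i+1}u_i=u_i$. Passing to a subsequence we have $\|(1-u_{i+1})\gamma(u_i)\|\to0$ for $\gamma\in\Gamma$. Put $h_n:=\frac1n\sum_{i=n+1}^{2n}u_i$ and $z:=(1-h_n)\in E_\infty$. Then $z$ commutes with $E$ and annihilates $J$. So $f\otimes x\mapsto f(z)x$ defines a homomorphism $\Lambda$ on $\Cyl(q)$. Its composition with $E_\infty\to D_\infty$ is the evaluation at $1$. Lemma \ref{L:seq} gives (i), and (ii) follows from (i) and Lemma \ref{L:basic}.

For (iii) it suffices to show that $e(\gamma\Lambda\varphi,\Lambda\varphi)\leq\eta$, where $\gamma$ acts coordinatewise on $E_\infty$. Put $z':=\gamma(z)$. We claim that for $f,g\in C[0,1]$,
\begin{equation}\label{E:order}
 f(z)g(z')=0\quad\text{if}\quad\max\operatorname{supp}g<\min\operatorname{supp}f .
\end{equation}
Indeed, on $u_{n+1},\dots,u_{2n}$ any character of the algebra they generate takes values of the form $0,\dots,0,\theta,1,\dots,1$. So for large $n$ there is an $i$ between $n$ and $2n$ with $g(1-h_n)=u_ig(1-h_n)$ and $f(1-h_n)u_{i+1}=0$. Then
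\[
 f(1-h_n)\gamma(g(1-h_n))=f(1-h_n)(1-u_{i+1})\gamma(u_i)\gamma(g(1-h_n))\to0 .
\]

Let $B$ be the domain of $\varphi$ and fix $\mu>0$. Choose $m$ with $|\varphi_s-\varphi_t|<\mu$ for $|s-t|\leq1/m$. Choose $f_0,\dots,f_m\geq0$ in $C[0,1]$ with $\sum f_j^2=1$ and $\operatorname{supp}f_j\subset\{t \mid |t-j/m|<1/m\}$. Since $\varphi_{j/m}\preceq q\varphi_*$, there are inner maps $T_j$ of $E$, with $T_0=\id$, such that $x_j:=T_j\varphi_*$ satisfies $|qx_j-\varphi_{j/m}|<\mu$.

In $E_\infty$ we write ``$a\approx_c a'$ on $y$'' if $(a-a')y=ry$ for some $r$ with $\|r\|\leq c$. If $\sum y_i^*y_i=1$ and $a_i\approx_ca_i'$ on $y_i$ for each $i$, then $\|\sum y_i^*(a_i-a_i')y_i\|\leq c$.

Let $b\in S_B$. The element $\varphi(b)-x_j(b)$ of $\Cyl(q)$ has norm less than $2\mu$ in every fibre over $\operatorname{supp}f_j$. Hence
\begin{equation}\label{E:local}
 \Lambda\varphi(b)\approx_{2\mu}x_j(b)\quad\text{on }f_j(z).
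\end{equation}
Apply $\gamma$ to \eqref{E:local}. We find that $\gamma\Lambda\varphi(b)$ is within $2\mu$ of
\[
 \sum_jf_j(z')\gamma x_j(b)f_j(z')=\sum_{j,k}y_{kj}^*\,\gamma x_j(b)\,y_{kj},\qquad y_{kj}:=f_k(z)f_j(z').
\]
By \eqref{E:order} only the terms with $k\leq j+1$ occur. For $k=0$ we have $e(\gamma x_j,x_0)\leq e(\gamma\varphi_*,\varphi_*)\leq\eta$. For $1\leq k\leq j+1$ we have $Jf_k(z)=0$ and
\[
 e(q\gamma x_j,qx_k)\leq2\mu+e(\bar\gamma\varphi_{j/m},\varphi_{j/m})+e(\varphi_{j/m},\varphi_{k/m})\leq\eta+3\mu .
\]
In both cases there is an inner map $\sum_ic_{kji}^*(\cdot)c_{kji}$ of $E$, independent of $b$, such that
\[
 \gamma x_j(b)\approx_{\eta+4\mu}\sum_ic_{kji}^*x_k(b)c_{kji}\quad\text{on }y_{kj}.
\]
Finally $c_{kji}y_{kj}=f_k(z)c_{kji}f_j(z')$, so by \eqref{E:local} we have $x_k(b)\approx_{2\mu}\Lambda\varphi(b)$ on $c_{kji}y_{kj}$. The inner map of $E_\infty$ with coefficients $c_{kji}y_{kj}$ therefore shows that $e(\gamma\Lambda\varphi,\Lambda\varphi)\leq\eta+8\mu$.
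\end{proof}

\section{The isomorphism theorem}\label{S:iso}

\begin{defn}
Let $\delta>0$. A homomorphism $\alpha:A\to B$ of \Oa s is a \emph{$\delta$-equivalence} with \emph{retraction} $\pi:B\to A$ if $\pi\alpha\sim\id_A$ and there is a path $(G_t)$ of endomorphisms of $B$, from $G_0=\alpha\pi$ to $G_1=\id_B$, such that
\[
 \pi G_t\sim\pi\quad\text{and}\quad d(G_t\alpha,\alpha)\leq\delta\qquad\text{for all }t.
\]
\end{defn}

A one-sided estimate is enough to recognize such maps.

\begin{lem}\label{L:onesided}
Suppose that $\pi\alpha\sim\id_A$. Let $(H_t)$ be a path of endomorphisms of $B$ with $H_1\sim\id_B$ and $H_0\sim\lambda\pi$ for some $\lambda:A\to B$. If $\pi H_t\sim\pi$ and $e(H_t\alpha,\alpha)\leq\delta$ for all $t$, then $\alpha$ is a $\delta$-equivalence with retraction $\pi$.
\end{lem}

\begin{proof}
We have $H_0\sim H_0\alpha\pi$. So $(H_t)$ and $(H_t\alpha\pi)$ combine to a path $(K_t)$ from $\alpha\pi$ to $\id_B$ with $\pi K_t\sim\pi$ and $e(K_t\alpha,\alpha)\leq\delta$. For $(G_t)$ take $(\alpha\pi\vee K_t)$ followed by $(K_t\vee\id_B)$. These maps keep both properties, and they also satisfy $\alpha\preceq G_t\alpha$.
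\end{proof}

We shall invert a $\delta$-equivalence in three stages. First we show that its mapping cylinder deforms onto each of its two ends with no error at all.

\begin{lem}\label{L:cylinder}
Let $\alpha:A\to B$ be a $\delta$-equivalence. There are an \Oa{} $C$, homomorphisms $p:A\to C$ and $F:B\to C$, surjections $\sigma:C\to A$ and $\tau:C\to B$, and paths $(\Phi_s)$, $(\Psi_s)$ of endomorphisms of $C$ such that:
\begin{itemize}
\item[(i)] $\sigma p=\id_A$, $\tau F\sim\id_B$, $\tau p=\alpha$ and $d(F\alpha,p)\leq\delta$;
\item[(ii)] $\Phi_1=\id_C$, $\Phi_0$ factors through $\sigma$, $\sigma\Phi_s=\sigma$ and $\Phi_sp=p$;
\item[(iii)] $\Psi_1\sim\id_C$, $\Psi_0$ factors through $\tau$, $\tau\Psi_s\sim\tau$ and $\Psi_sF\preceq F$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\pi$ and $(G_t)$ be as in the definition. Put
\[
 C:=\{(a,g)\in A\oplus C([0,3],B) \mid g(0)=\alpha(a)\}.
\]
This is an extension of $A$ by $C_0((0,3],B)$, hence an \Oa. Define $\sigma(a,g):=a$, $\ev_t(a,g):=g(t)$, $\tau:=\ev_3$, $p(a):=(a,\alpha(a))$ and $\Phi_s(a,g):=(a,g(s\,\cdot))$. Then (ii) holds.

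Put $G:=\bigvee_sG_s$. Choose a path $(F_t)_{0\leq t\leq3}$ with $F_0=\alpha\pi$ and
\[
 F_t\sim\bigvee_{s\leq t}G_s\ \text{ on }[0,1],\qquad F_t\sim G\ \text{ on }[1,2],\qquad F_t\sim\bigvee_{s\geq t-2}G_s\ \text{ on }[2,3].
\]
Define $F$ by $\sigma F=\pi$ and $\ev_tF=F_t$. We have $\pi F_t\sim\pi$ and $d(F_t\alpha,\alpha)\leq\delta$, so (i) follows from Lemma \ref{L:basic}(ii).

For (iii) we extend $(\ev_t)$ to a loop $\ell_t:C\to B$, $-2\leq t\leq3$. Since $\sigma\sim\pi\alpha\sigma=\pi\ev_0$, the maps $\pi\ev_t$ provide a path $m_t:C\to A$, $-1\leq t\leq0$, with $m_0=\sigma$, $m_{-1}=\pi\tau$ and $m_tF\sim\pi$. Put
\[
 \ell_t:=G_{-1-t}\,\tau\ \text{ on }[-2,-1],\qquad\ell_t:=\alpha m_t\ \text{ on }[-1,0],\qquad\ell_t:=\ev_t\ \text{ on }[0,3].
\]
Then $\ell_{-2}=\ell_3=\tau$. Moreover $\ell_tF\preceq G$ for all $t$, and $\ell_tF\sim F_0$ on $[-1,0]$. Identify the circle obtained by gluing the ends of $[-2,3]$ with $\mathbb{T}$, so that $\ell$ is a homomorphism $C\to B\otimes C(\mathbb{T})$. By functional calculus each unitary $u\in\Ot$ gives a homomorphism $\ell[u]:C\to B\otimes\Ot$. Lemma \ref{L:basic} shows that $\ell[u]F\preceq G\otimes1$. If $u$ is the scalar corresponding to the point $t$, then $\ell[u]=\ell_t\otimes1$.

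We define unitaries $u_{s,t}\in\Ot$ for $(s,t)\in[0,1]\times[0,3]$. Outside the open square $(0,1)\times(1,2)$ they are the scalars corresponding to the following points:
\[
\begin{array}{ll}
 -1+s(t+1)\quad\text{if }t\leq1,&\qquad 3-s(3-t)\quad\text{if }t\geq2,\\[2pt]
 t\quad\text{if }s=1,&\qquad -t\quad\text{if }s=0,\ 1\leq t\leq2 .
\end{array}
\]
These prescriptions agree where they overlap. They extend continuously over the square, because the unitary group of $C(\mathbb{T})\otimes\Ot$ is connected. Since $\ell[u_{s,0}]=\alpha m_{s-1}\otimes1$, the formula
\[
 \Psi_s':=\big(m_{s-1}\otimes1,\ t\mapsto\ell[u_{s,t}]\big)
\]
defines a path of homomorphisms $C\to C\otimes\Ot$. We have $\Psi_1'=\id\otimes1$ and $(\tau\otimes\id)\Psi'_s=\tau\otimes1$. The map $\Psi_0'$ vanishes on $\ker\tau$, because it involves only $m_{-1}$ and the $\ell_t$ with $t\in[-2,-1]$.

We check fibrewise that $\Psi_s'F\preceq F\otimes1$. Over $0$ this follows from $m_{s-1}F\sim\pi$. Over $t\in(0,1]$ it holds because $\ell_{t'}F\preceq F_t$ for $-1\leq t'\leq t$. Over $t\in[2,3]$ it holds because $F_{t'}\preceq F_t$ for $t'\geq t$. Over $[1,2]$ it holds because $F_t\sim G$. Thus $\Psi_s:=\kappa\Psi_s'$ satisfies (iii).
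\end{proof}

The cylinder need not be an absolute retract. In the second stage we replace it by one, at the price of an arbitrarily small error. The idea is to make a map almost invariant under an endomorphism $\gamma$ by joining to it its translates under $\gamma,\gamma^2,\dots,\gamma^N$, each contracted a little more than the preceding one.

\begin{prop}\label{P:span}
For every absolute retract $A$ there is a modulus $\omega_1$ with the following property. Let $B$ be an absolute retract, $\alpha:A\to B$ a $\delta$-equivalence and $\xi>0$. Then there are an absolute retract $M$ and $\xi$-equivalences $\wt p:A\to M$, $\wt F:B\to M$ such that $d(\wt F\alpha,\wt p)\leq\omega_1(\delta)$. Moreover, $\wt F$ has a surjective retraction $\wt\tau$ with $\wt\tau\wt p\sim\alpha$.
\end{prop}

\begin{proof}
We keep the notation of Lemma \ref{L:cylinder}. Let $M:=\CF{\infty}\otimes\Ot$ and choose a surjection $q:M\to C\otimes\Ot\cong C$. Put $\wt\sigma:=\sigma q$ and $\wt\tau:=\tau q$. Write $\Psi_0=\lambda\tau$ and let $\wt\lambda:B\to M$ be a lift of $\lambda$. By Lemma \ref{L:paths}(i) there is a path $(\wt\Psi_s)$ from $\wt\lambda\wt\tau$ to $\id_M$ such that each $q\wt\Psi_s$ is equivalent to some $\Psi_{s'}q$. In particular $\wt\tau\wt\Psi_s\sim\wt\tau$. The map $\wt\Psi:=\bigvee\wt\Psi_s$ preserves $\ker q$. It induces on $C$ a map $\bar\Psi\preceq\bigvee\Psi_s$, so $\bar\Psi F\preceq F$. Construct $(\wt\Phi_s)$, $\wt\Phi$ and $\bar\Phi$ in the same way from $(\Phi_s)$; then $\bar\Phi p\preceq p$.

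By Lemma \ref{L:onesided} it suffices to find lifts $\wt p$ of $p$ and $\wt F$ of $F$ with
\begin{equation}\label{E:goal}
 e(\wt\Phi\wt p,\wt p)\leq\xi,\qquad e(\wt\Psi\wt F,\wt F)\leq\xi,\qquad d(\wt F\alpha,\wt p)\leq\omega_1(\delta).
\end{equation}

We begin with compatible contractions of $A$ and $B$. Fix $o:A\to\Ot$. By Lemma \ref{L:paths}(i), with $D=0$, there is a path $(a_t)$ of endomorphisms of $A$ such that $a_0$ is $o$ followed by an embedding of $\Ot$, and $a_t=\id$ for $t\geq1/2$. Let $\omega$ be the modulus given for this path by Lemma \ref{L:basic}(i). It depends only on $A$. Let $(b_t)$ be the path consisting of $\alpha a_t\pi$ for $t\leq1/2$ and $G_{2t-1}$ for $t\geq1/2$. Then $d(b_t\alpha,\alpha a_t)\leq\delta$. Hence, for homomorphisms $p',F'$ of $A,B$ into the same algebra,
\begin{equation}\label{E:contract}
 d(F'b_t\alpha,p'a_t)\leq\delta+\omega(d(F'\alpha,p')).
\end{equation}

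Choose $\iota:\Ot\to M$. We have $q\iota o\sim pa_0$ and $q\iota o\pi\sim Fb_0$. So there is a collar with base $\iota o$ and path $(pa_t)$, and a collar with base $\iota o\pi$ and path $(Fb_t)$. By \eqref{E:contract} and Lemma \ref{L:collar}(i),(ii) they yield lifts $p'$ of $p$ and $F'$ of $F$ with
\[
 d(F'\alpha,p')\leq\delta':=2\delta+\omega(\delta).
\]

Put $\gamma:=\wt\Phi\vee\wt\Psi$ and $P_t:=F'b_t$. Choose $N$ so that both $P_t$ and $p'a_t$ vary by at most $\xi/2$ on intervals of length $1/N$. Define
\[
 L_t:=\bigvee_{s\leq t}P_s,\qquad U_t:=\bigvee_{s\geq t}P_s,\qquad H_t:=\bigvee_{k=0}^N\gamma^kL_{(t-k/N)_+}.
\]
For $k<N$ we have $e(\gamma^{k+1}L_{(t-k/N)_+},\gamma^{k+1}L_{(t-(k+1)/N)_+})\leq\xi/2$. Also $\gamma^kL_0\sim L_0$ for all $k$, because $P_0$ factors through $\Ot$. Therefore
\[
 e(\gamma H_t,H_t)\leq\xi/2,\qquad H_0\sim L_0,\qquad L_1\preceq H_1 .
\]
Consider the collar with base $H_1$ whose path is $q(H_t\vee L_1)$, as $t$ goes from $1$ to $0$, followed by $qU_t$, as $t$ goes from $0$ to $1$. This path decreases for $\preceq$ and ends at $F$. We have $\wt\Psi\preceq\gamma$ and $\bar\Psi qP_t\sim\bar\Psi Fb_t\preceq qP_t$. So the collar satisfies the hypotheses of Lemma \ref{L:collar}(iii) for $\wt\Psi$, with $\eta=\xi/2$.

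Make the same construction with $p'a_t$ in place of $P_t$, keeping $\gamma$ and $N$. It gives a collar that ends at $p$ and satisfies those hypotheses for $\wt\Phi$. By \eqref{E:contract}, the first collar composed with $\alpha$ is within $\delta+\omega(\delta')$ of the second. Lemma \ref{L:collar}, with $\Gamma=\{\wt\Phi,\wt\Psi\}$, now gives \eqref{E:goal} with $\omega_1(\delta):=2\delta+\omega(2\delta+\omega(\delta))$.
\end{proof}

In the third stage $M$ is realized as a quotient of $A$. This requires the following property.

\begin{defn}
Let $q_A:A\to D$ be a surjection of \Oa s. The pair $(A,q_A)$ is in \emph{general position} if, for every surjection $q:E\to D$ of \Oa s, the surjections are dense among the homomorphisms $\varphi:A\to E$ with $q\varphi\sim q_A$. When $D=0$ we say that $A$ is in general position.
\end{defn}

\begin{prop}\label{P:invert}
Let $A$ be an absolute retract and let $(A,q_A)$ be in general position. There is a modulus $\omega_2$ with the following property. Let $B$ be an absolute retract, $q_B:B\to D$ a surjection and $\alpha:A\to B$ a $\delta$-equivalence with $q_B\alpha\sim q_A$. Then for every $\eta>0$ there is a $3\eta$-equivalence $\beta:B\to A$ such that
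\[
 d(\beta\alpha,\id_A)\leq\omega_2(\delta)\quad\text{and}\quad q_A\beta\sim q_B .
\]
\end{prop}

\begin{proof}
Let $\pi$ and $(G_t)$ belong to $\alpha$. A positive number $\xi\leq\min(\delta,\eta)$ will be fixed below. Apply Proposition \ref{P:span} and drop the tildes. We get $\xi$-equivalences $p:A\to M$ and $F:B\to M$, with retractions $\sigma,\tau$ and paths $(G^p_t),(G^F_t)$. Since $q_B\tau p\sim q_A$, there are surjections $j:A\to M$ arbitrarily close to $p$ with $q_B\tau j\sim q_A$. By Lemma \ref{L:paths}(ii) we can choose one that is joined to $p$ by a path $(j_t)$ with $d(j_t,j)\leq\xi$.

We have $d(F\alpha,j)\leq\delta_1:=\omega_1(\delta)+\delta$. Join $j$ to $F\alpha$ by a path $(\theta_t)$ as in Lemma \ref{L:paths}(iii). Let $P_t:B\to M$, $0\leq t\leq1$, be the path $(\theta_t\pi)$ followed by $(FG_t)$. Then
\[
 P_0=j\pi,\qquad P_1=F,\qquad d(P_t\alpha,j)\leq\delta_2:=\omega_A(\delta_1)+\delta_1+\delta .
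\]
By Lemmas \ref{L:paths}(iii) and \ref{L:basic}(i) we can arrange that $d(P_s,P_t)\leq\eta$ for $|s-t|\leq1/N$, where \emph{$N$ does not depend on $\xi$}. Now choose $\zeta>0$ so that $(N+1)\zeta\leq\delta$ and so that $d(\varphi,\psi)\leq3\zeta$ implies $d(\varphi\pi,\psi\pi)\leq\eta$. Then fix $\xi$ with $\omega_A(4\xi)\leq\zeta$.

All collars below are taken over the surjection $j$. Consider the collar on $M$ with base $\sigma$ and path $(j_t\sigma)$ followed by $(G^p_t)$. It ends at $\id_M$. Composed with $p$, it is within $2\xi$ of the constant collar $\id_A$. Lemma \ref{L:collar} gives $r:M\to A$ with $jr\sim\id_M$ and $d(rp,\id_A)\leq3\xi$. Thus $d(rj,\id_A)\leq4\xi$ and $jrj\sim j$. By Lemma \ref{L:paths}(ii) there is a path $(\gamma_t)$ from $\id_A$ to $rj$ with
\[
 j\gamma_t\sim j,\qquad d(\gamma_t,\id_A)\leq\zeta .
\]
Put $\gamma:=\bigvee\gamma_t$. It preserves $\ker j$ and induces on $M$ a map equivalent to the identity. Also $d(\gamma,\id_A)\leq\zeta$, whence $d(\gamma^krj,\id_A)\leq(k+1)\zeta$ and $d(\gamma rj,rj)\leq3\zeta$.

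As before, put $L_t:=\bigvee_{s\leq t}P_s$ and $U_t:=\bigvee_{s\geq t}P_s$, and let
\[
 H:=\bigvee_{k=0}^N\gamma^krL_{1-k/N}:B\to A .
\]
Then $e(\gamma H,H)\leq\eta$. For the terms with $k<N$ this follows from the choice of $N$. For the last term it follows from $d(\gamma^{N+1}rj\pi,\gamma^Nrj\pi)\leq d(\gamma rj\pi,rj\pi)\leq\eta$. Furthermore,
\[
 jH\sim L_1\sim U_0,\qquad d(H\alpha,\id_A)\leq\delta_2+\delta,\qquad d(U_t\alpha,j)\leq\delta_2 .
\]
Apply Lemma \ref{L:collar}, with $\Gamma=\{\gamma\}$, to the collar with base $H$ and decreasing path $(U_t)$. We obtain $\beta:B\to A$ with
\[
 j\beta\sim F,\qquad e(\gamma\beta,\beta)\leq2\eta,\qquad d(\beta\alpha,\id_A)\leq\omega_2(\delta):=\delta_2+2\delta .
\]

Put $\pi':=\tau j$. Then $\pi'\beta\sim\tau F\sim\id_B$ and $q_A\beta\sim q_B\pi'\beta\sim q_B$. The paths $(\gamma_t)$ and $(rG^F_tj)$ together join $\id_A$ to $rF\pi'$. Along them we have $\pi'\gamma_t\sim\pi'$ and $\pi'rG_t^Fj\sim\tau G^F_tj\sim\pi'$. We also have $e(\gamma_t\beta,\beta)\leq2\eta$. Finally, $rG^F_tj\beta\sim rG_t^FF$ is within $\xi$ of $rF\sim rj\beta\preceq\gamma\beta$, so $e(rG^F_tj\beta,\beta)\leq3\eta$. Lemma \ref{L:onesided} shows that $\beta$ is a $3\eta$-equivalence.
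\end{proof}

\begin{thm}\label{T:iso}
Let $A$ and $B$ be absolute retracts, with surjections $q_A$ and $q_B$ onto the same algebra $D$. If $(A,q_A)$ and $(B,q_B)$ are in general position, there is an isomorphism $\theta:A\to B$ with $q_B\theta\sim q_A$. In particular, any two absolute retracts in general position are isomorphic.
\end{thm}

\begin{proof}
Lift $q_B$ through $q_A$ and use general position to get a surjection $\pi:B\to A$ with $q_A\pi\sim q_B$. Let $\alpha_1$ be a lift of $\id_A$ through $\pi$. Then $q_B\alpha_1\sim q_A$. By Lemma \ref{L:paths}(i) there is a path $(G_t)$ from $\alpha_1\pi$ to $\id_B$ with $\pi G_t\sim\pi$. Since $d\leq2$ always, $\alpha_1$ is a $2$-equivalence.

We apply Proposition \ref{P:invert} alternately in the two directions, to choose $\beta_1,\alpha_2,\beta_2,\dots$. Along the way we choose increasing finite sets $X_k\subset A$ and $Y_k\subset B$ with dense unions, such that $X_1=\emptyset$, $\alpha_k(X_k)\subset Y_k$ and $\beta_k(Y_k)\subset X_{k+1}$. We require
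\[
 \|\beta_k\alpha_k(a)-a\|<2^{-k}\quad(a\in X_k),\qquad\|\alpha_{k+1}\beta_k(b)-b\|<2^{-k}\quad(b\in Y_k).
\]
This is possible for the following reason. For $k>1$, the set $X_k$ is known before $\alpha_k$ is chosen, and $\alpha_k$ can be taken to be a $\delta$-equivalence for any prescribed $\delta$. If $\delta$ is small enough then, by Lemma \ref{L:unique}(i), any $\beta_k$ given by Proposition \ref{P:invert} satisfies the first inequality after a unitary conjugation. Such a conjugation does not affect its other properties. The second inequality is arranged in the same way.

By Elliott's approximate intertwining, see \cite[Section 2.3]{R}, the $\alpha_k$ converge pointwise to an isomorphism $\theta$. Since $q_B\alpha_k\sim q_A$ for every $k$, we have $q_B\theta\sim q_A$.
\end{proof}

\section{Free groups}\label{S:free}

It remains to verify general position. Density of generators was proved in \cite{Th} for $\mathcal{Z}$-stable algebras of real rank zero. We need a version for unitaries with no assumption on the real rank.

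\begin{lem}\label{L:generic}
In an \Oa{} $E$, every pair of unitaries can be approximated by pairs of unitaries that generate $E$.
\end{lem}

\begin{proof}
Let $u,v\in E$ be unitaries and put $\mathcal{E}:=E\otimes M_4(\Ot)=M_4(E\otimes\Ot)$. The embedding of $E$ in $\mathcal{E}$ is a limit of isomorphisms, because $M_4(\Ot)\cong\Ot$. By the Baire category theorem it is therefore enough to find unitaries $u',v'\in\mathcal{E}$, close to $u\otimes1$ and $v\otimes1$, such that $C^*(u',v')$ comes as close as we wish to a given element of $\mathcal{E}$.

Let $h:=\operatorname{diag}(0,\pi,h_3,h_4)\in M_4(\Ot)$, where $h_3$ and $h_4$ are self-adjoint with spectra $[-\pi/2,\pi/2]$ and $[\pi/2,3\pi/2]$. Then $w:=\exp(ih)$ has full spectrum. Any two unitaries of $\Ot$ with full spectrum are approximately unitarily equivalent \cite[Theorem 1.13]{KP}. By Lemmas \ref{L:basic}(ii) and \ref{L:unique}(i), so are $u^k\otimes w$ and $1\otimes w$ in $C^*(u)\otimes M_4(\Ot)$. For a unitary $V$ in this algebra put
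\[
 u':=V\big(u\otimes\exp(ih/k)\big)V^* .
\]
As $V$ commutes with $u\otimes1$, we have $\|u'-u\otimes1\|\leq2\pi/k$. For a fixed large $k$ we can choose $V$ so that $(u')^k$ is arbitrarily close to $1\otimes w$. Hence it suffices to find $v'$ close to $v\otimes1$ such that $\mathcal{G}:=C^*(1\otimes w,v')$ equals $\mathcal{E}$.

The algebra $E\otimes\Ot$ absorbs a UHF algebra, so it is singly generated \cite{OZ}. It is thus generated by two positive invertible elements $a,b$ of small norm. Let $e_{ij}$ be the matrix units of $M_4$ and put $R_{ij}(x):=\exp(x(e_{ij}-e_{ji}))$. For a small scalar $t>0$ let
\[
 W:=R_{12}(t)R_{13}(a)R_{24}(b),\qquad v':=(v\otimes1)W .
\]
The positive and negative parts of $\operatorname{Re}(1\otimes w)$ have the form $g_+=\operatorname{diag}(1,0,g_3,0)$ and $g_-=\operatorname{diag}(0,1,0,g_4)$. We compute
\[
 y:=g_+v'g_-=(\sin t)(v\otimes1)\big((\cos b)e_{12}+(\sin b)g_4e_{14}\big).
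\]
So $yy^*$ is an invertible element of $e_{11}\mathcal{E}e_{11}$, and $e_{11}\in\mathcal{G}$. In the same way $g_-v'g_+$ gives $e_{22}\in\mathcal{G}$. With $P:=e_{11}+e_{22}$ we have
\begin{align*}
 e_{11}v'^*Pv'(1-P)&=(\cos a\sin a)e_{13},\\
 e_{22}v'^*Pv'(1-P)&=(\cos b\sin b)e_{24},\\
 e_{11}v'^*e_{11}v'e_{22}&=(\cos t\sin t)(\cos a\cos b)e_{12}.
\end{align*}
The first two identities show that $\mathcal{G}$ contains $e_{13}$, $ae_{11}$, $e_{24}$ and $be_{22}$. The third then gives $e_{12}\in\mathcal{G}$. Thus $\mathcal{G}=\mathcal{E}$.
\end{proof}

\begin{thm}\label{T:free}
Let $2\leq n\leq\infty$. An \Oa{} is isomorphic to $\CF{n}\otimes\Ot$ if and only if it is an absolute retract in general position. Consequently, for all $2\leq m,n\leq\infty$,
\[
 \CF{m}\otimes\Ot\cong\CF{n}\otimes\Ot ,
\]
and $\Pri(\CF{m})$ is homeomorphic to $\Pri(\CF{n})$.
\end{thm}

\begin{proof}
We saw in Section \ref{S:AR} that $\CF{n}\otimes\Ot$ is an absolute retract. Lemma \ref{L:generic}, applied to the first two generators, shows that every homomorphism of $\CF{n}$ into an \Oa{} is a limit of surjections. The properties of the operation $\varphi_0\mapsto\varphi_0^\sharp$ carry this over to $\CF{n}\otimes\Ot$. Now apply Theorem \ref{T:iso}. Tensoring with the simple nuclear algebra $\Ot$ does not change the primitive ideal space.
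\end{proof}

\begin{rem}
The group $K_1$ shows that $\Ot$ cannot be replaced by $\mathcal{O}_\infty$, by the Jiang--Su algebra or by a UHF algebra. On the other hand, the isomorphism can be tensored with any $C^*$-algebra. So, for every discrete group $H$, the space $\Pri(C^*(\mathbb{F}_n\times H))$ is also independent of $n\geq2$.
\end{rem}

We turn to the extension of homeomorphisms. By analogy with $Z$-sets, we call a surjection $q_A:A\to D$ a \emph{$Z$-quotient} if $\id_A$ is a limit of endomorphisms $\psi$ with $1\in\psi(\ker q_A)$.

\begin{prop}\label{P:Z}
If $A$ is an absolute retract in general position and $q_A$ is a $Z$-quotient, then $(A,q_A)$ is in general position.
\end{prop}

\begin{proof}
Put $I:=\ker q_A$. For homomorphisms $\psi$ of $A$ into a given \Oa, the condition $1\in\psi(I)$ is open, and by hypothesis it is dense. So the surjections that satisfy it are dense.

Let $q:E\to D$ be a surjection. Let $\mathcal{Y}$ be the completely metrizable space of the collars $\psi:A\to\Cyl(q)$ with $\psi_1\sim q_A$. For $0<t<1$ denote by $\psi^t$ the restriction of $\psi$ to $[0,t]$. Let $\mathcal{Y}_t$ be the set of the $\psi\in\mathcal{Y}$ such that $\psi^t$ and $\psi_1$ are surjective and $1\in\psi^t(I)$. It is a unitarily invariant $G_\delta$ set.

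We claim that $\mathcal{Y}_t$ is dense. Given $\psi\in\mathcal{Y}$, approximate $\psi^t$ by a surjection $\chi$ with $1\in\chi(I)$. Extend $\chi$ over $[t,1]$ in three pieces: a path of small $d$-diameter from $\chi_t$ to $\psi_t$, then $(\psi_s)_{s\geq t}$, then a path of equivalent maps from $\psi_1$ to $q_A$. If the first and last pieces occupy short intervals, the result is $d$-close to $\psi$ by Lemma \ref{L:basic}(ii). The claim follows from Lemma \ref{L:unique}(i).

Let $\psi$ belong to $\mathcal{Y}_t$ for all rational $t$. We show that $\psi$ is surjective. Suppose that $y\in\Cyl(q)$ vanishes on $[t,1]$, with $t$ rational. There is a positive contraction $c\in I$ with $\psi^t(c)=1$. Since $\psi_1(c)=0$, the element $c':=(2c-1)_+$ satisfies $\psi(c')=0$ on $[t',1]$ for some rational $t'\in(t,1)$. Choose $a\in A$ with $\psi(a)=y$ on $[0,t']$. Then $\psi(ac')=y$. Thus $\psi(A)$ contains the kernel of the evaluation at $1$. As $\psi_1$ is surjective, so is $\psi$.

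Now let $\varphi:A\to E$ satisfy $q\varphi\sim q_A$, and let $x\in E$. Approximate the constant collar $\varphi$ by a surjection $\psi\in\mathcal{Y}$, and choose $a$ with $\psi(a)=x$. In Lemma \ref{L:collar}, $\Lambda\psi$ is then close to $\varphi$ and takes $a$ to $x$. So some unitary conjugate $\varphi'$ of some $\psi^{(n)}$ is close to $\varphi$ and takes $a$ close to $x$. It also satisfies $q\varphi'\sim q_A$. Another application of the Baire category theorem finishes the proof.
\end{proof}

Call a closed subset of $\Pri(\CF{n})$ \emph{amenable} if the corresponding quotient of $\CF{n}$ is nuclear and each of its simple quotients has a tracial state. Examples are the closed subsets of the torus of characters and the finite sets of kernels of finite dimensional irreducible representations.

\begin{thm}\label{T:extension}
Let $2\leq m,n\leq\infty$. Every homeomorphism between amenable closed subsets of $\Pri(\CF{m})$ and $\Pri(\CF{n})$ extends to a homeomorphism of the whole spaces. In particular, the kernel of any finite dimensional irreducible representation of $\mathbb{F}_n$ is carried to the kernel of the trivial representation by a homeomorphism of $\Pri(\CF{n})$.
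\end{thm}

\begin{proof}
Let $I$ be the ideal of $\CF{n}$ that corresponds to an amenable closed set. We show first that $\CF{n}\otimes\Ot\to(\CF{n}/I)\otimes\Ot$ is a $Z$-quotient. By Lemma \ref{L:generic} there are unitaries $a_i$, as close to $1$ as we wish, that generate $\Ot$. Define $\psi:\CF{n}\to\CF{n}\otimes\Ot$ on the canonical generators by $\psi(u_i):=u_i\otimes a_i$. Then $\psi^\sharp$ is $d$-close to the identity, so it suffices to prove that $1\in\psi(I)$.

If not, the range of $\psi$ has a simple quotient that is also a quotient of $\CF{n}/I$. This quotient is nuclear and has a tracial state. So the range of $\psi$ has an amenable trace, see \cite[Chapter 6]{BO}. In a faithful representation of $\CF{n}\otimes\Ot$, this trace extends to a state on all bounded operators that is invariant under each $\Ad(u_i\otimes a_i)$. Its restriction to $1\otimes\Ot$ is invariant under each $\Ad a_i$, hence tracial. But $\Ot$ has no tracial state.

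Let now $D_1$ and $D_2$ be the quotients that correspond to the two given closed sets. By Kirchberg's theorem \cite{G}, every homeomorphism between the primitive ideal spaces of two nuclear \Oa s is induced by an isomorphism. So we may identify $D_1\otimes\Ot$ and $D_2\otimes\Ot$ with one algebra $D$, in such a way that the given homeomorphism becomes the identity of $\Pri(D)$. Denote by $q_1,q_2$ the two quotient maps onto $D$. Proposition \ref{P:Z} and Theorem \ref{T:iso} give an isomorphism $\theta:\CF{m}\otimes\Ot\to\CF{n}\otimes\Ot$ with $q_2\theta\sim q_1$. Equivalent homomorphisms pull back ideals in the same way. Hence $\theta(q_1^{-1}(P))=q_2^{-1}(P)$ for every $P\in\Pri(D)$, and $\theta$ induces the required extension.
\end{proof}

\end{document}
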